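# Generic closed abelian subgroups of Aut(μ) and Iso(𝕌) are unique up to conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the group of measure-preserving transformations of a standard probability space, or the isometry group of the Urysohn space. We prove that there is one closed subgroup $H\le G$ such that, for every countable abelian group $\Gamma$ of unbounded exponent, the closure of the image of a generic homomorphism $\Gamma\to G$ is conjugate to $H$. In particular, generic measure-preserving transformations have conjugate centralizers. The group $H$ is a Lévy group, and for the Urysohn space it has no nontrivial unitary representation. This answers a question of Melleray and Tsankov and a question of Glasner and Weiss.

## 1. Introduction

Throughout, $G$ is either $\mathrm{Aut}(\mu)$, where $(X,\mu)$ is an atomless standard probability space, or $\mathrm{Iso}(\mathbb U)$, where $\mathbb U$ is the Urysohn space. For a countable group $\Gamma$, the space $\mathrm{Hom}(\Gamma,G)\subseteq G^\Gamma$ is Polish. A property is *generic* if it holds on a comeager set.

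An abelian group is *bounded* if it has finite exponent, and *unbounded* otherwise. By Prüfer's theorem, a bounded group is a direct sum of groups $\mathbb Z/p^n$. It has *property* $(*)$ if, whenever $\mathbb Z/p^n$ occurs in this sum, some $\mathbb Z/p^k$ with $k\ge n$ occurs infinitely often.

A Polish group is *Lévy* if it has an increasing sequence of compact subgroups $K_n$ with dense union whose Haar measures $m_n$ concentrate. This means that $m_n(B_nV\cap K_n)\to1$ for every identity neighbourhood $V$ and all Borel sets $B_n\subseteq K_n$ with $\liminf m_n(B_n)>0$. Lévy groups are extremely amenable.

### Previous results

Melleray and Tsankov [MT, Theorems 1.4, 5.1, 6.3] proved that $\overline{\pi(\Gamma)}$ is extremely amenable for generic $\pi\in\mathrm{Hom}(\Gamma,G)$, provided that $\Gamma$ is abelian and is unbounded or has $(*)$. They also showed that this proviso is necessary. For unitary representations of unbounded groups they proved more: the generic closure is a single group, $L^0(\mathbb T)$. Two questions remained.

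1. [MT, Question 1.3] Is there a Polish group $H$ such that $\overline{\langle T\rangle}\cong H$ for generic $T\in G$? Can one take $H=L^0(\mathbb T)$?
2. (Glasner and Weiss [GW]) Is $\overline{\langle T\rangle}$ a Lévy group for generic $T\in\mathrm{Aut}(\mu)$?

The strongest results I know on these questions are due to Solecki. For generic $T\in\mathrm{Aut}(\mu)$, the group $\overline{\langle T\rangle}$ contains a dense increasing union of tori [S1], and it is not isomorphic to $L^0(\mathbb T)$ [S2]. These results leave open the existence of $H$ for both groups $G$, the $L^0(\mathbb T)$ question for $\mathrm{Iso}(\mathbb U)$, and Question 2.

There are parallel results for a different space, that of invariant metrics on an abelian group. Doucha [D1] proved that a group isomorphic to its own countable direct sum has a generic completion. Codenotti and Lupini [CL] proved that the generic completions of $\bigoplus_{\mathbb N}\mathbb Q/\mathbb Z$ and $\bigoplus_{\mathbb N}\mathbb Z/N$ are Lévy and strongly exotic. An invariant metric describes a single orbit. With several orbits, the amalgamation property fails for isometric actions of finite abelian groups [D2, Proposition 2.15].

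### New results

**Theorem A.** *For every countably infinite abelian group $\Gamma$ there is a closed subgroup $H_G(\Gamma)\le G$ such that $\overline{\pi(\Gamma)}$ is conjugate in $G$ to $H_G(\Gamma)$ for generic $\pi\in\mathrm{Hom}(\Gamma,G)$. One and the same subgroup $H_G$ works for all unbounded $\Gamma$.*

**Theorem B.** *If $\Gamma$ is unbounded or has $(*)$, then $H_G(\Gamma)$ is a Lévy group, with respect to a sequence of finite subgroups.*

**Theorem C.** *If $\Gamma$ is unbounded or has $(*)$, then every strongly continuous unitary representation of $H_{\mathrm{Iso}(\mathbb U)}(\Gamma)$ is trivial. In particular, $H_{\mathrm{Iso}(\mathbb U)}$ is isomorphic neither to $L^0(\mathbb T)$ nor to $H_{\mathrm{Aut}(\mu)}$.*

Theorem A answers the first part of Question 1 positively for both groups, with conjugacy in place of isomorphism. Theorem C settles the remaining case of the second part. Theorem B answers Question 2 and strengthens the extreme amenability theorems of [MT] for $G$, under the same hypotheses.

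In contrast with Theorem A, the conjugacy class of each individual $\pi$ is meager [FW, M2]. The subgroup $H_G$ behaves like a maximal torus in the sense of Baire category. Write $C(T)$ for the centralizer of $T$.

**Corollary D.**

1. *$H_G$ is a maximal abelian subgroup of $G$, and $C(T)$ is conjugate to $H_G$ for all $T$ in a comeager set $\Omega\subseteq G$.*
2. *For all $S,T\in\Omega$, the element $S$ is conjugate to a limit of powers of $T$.*
3. *A conjugation-invariant set $B\subseteq G$ with the Baire property is comeager in $G$ if and only if $B\cap H_G$ is comeager in $H_G$.*

The main idea is to replace $\mathbb Z$ by a torsion group $\Lambda$ with many automorphisms. We show that $\mathrm{Aut}(\Lambda)\times G$ has a comeager orbit in $\mathrm{Hom}(\Lambda,G)$. This follows from an approximate form of the weak amalgamation property (see [KR] for the discrete notion, which also goes back to Ivanov). We then transfer the result from $\Lambda$ to other groups.

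### Results quoted from [MT]

A continuous map between Polish spaces is *category-preserving* if preimages of meager sets are meager. Below, $\Gamma$ is a countable abelian group.

- **(MT1)** If $\Gamma$ is unbounded, the $\pi$ with $\overline{\pi(\Gamma)}\cong L^0(\mathbb T)$ are dense in $\mathrm{Hom}(\Gamma,G)$ [Theorem 1.4].
- **(MT2)** If $\Gamma$ is unbounded, the homomorphisms with dense image are dense in $\mathrm{Hom}(\Gamma,\mathbb T^m)$ [Lemma 2.2].
- **(MT3)** $C(T)=\overline{\langle T\rangle}$ for generic $T\in G$ [Theorem 1.6].
- **(MT4)** A continuous map $f$ is category-preserving if and only if the image of every nonempty open set is somewhere dense. In that case every comeager set is comeager in the fibre $f^{-1}(y)$ for generic $y$ [Proposition A.3, Theorem A.5].

## 2. Tools

Countable abelian groups are written additively. We treat the two groups $G$ together.

In the *measure case*, a *structure* is a separable probability measure algebra, with the metric given by the measure of the symmetric difference. Embeddings are measure-preserving Boolean homomorphisms, and $M$ is the measure algebra of $(X,\mu)$.

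In the *metric case*, a structure is a complete separable metric space. Embeddings are isometric maps, and $M=\mathbb U$.

In both cases $G=\mathrm{Aut}(M)$, and its topology is generated by the left-invariant pseudometrics
$$d_A(g,h)=\max_{a\in A}d(ga,ha),\qquad A\subseteq M\text{ finite and nonempty}.$$
All actions are by automorphisms. We use two standard facts.

- **Universality.** Every action of a countable group on a structure embeds equivariantly in an action on $M$. In the measure case, take the product with the trivial action on $X$. In the metric case, use Katětov's construction [P1, Chapter 5].
- **Homogeneity.** Every embedding $M\to M$ agrees on any given finite set with an element of $G$. In the metric case this also holds for isometric maps defined on subsets of $M$.

Say that two actions $\pi,\pi'$ *agree on* $F\times A$ if $\pi(\gamma)a=\pi'(\gamma)a$ for all $\gamma\in F$ and $a\in A$. Every neighbourhood of $\pi$ contains all actions that agree with $\pi$ on some finite set $F\times A$.

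**Lemma 2.1.** *Let $\Delta\le\Gamma$ be countable groups and $\rho\in\mathrm{Hom}(\Delta,G)$. Let $\sigma$ be an action of $\Gamma$ on a structure $Y$, and let $e:M\to Y$ be a $\Delta$-equivariant embedding. Given finite sets $F\subseteq\Delta$ and $A\subseteq M$, there is $\sigma'\in\mathrm{Hom}(\Gamma,G)$ that agrees with $\rho$ on $F\times A$ and satisfies*
$$d(\sigma'(\gamma)a,\sigma'(\gamma')a)=d(\sigma(\gamma)ea,\sigma(\gamma')ea)\qquad(\gamma,\gamma'\in\Gamma,\ a\in A).$$
*If $Y=M$, then $\sigma'$ can be taken conjugate to $\sigma$. In the metric case, it suffices that $e$ be defined on a $\rho$-invariant set containing $A$.*

*Proof.* By universality, assume $Y=M$. Choose $g\in G$ agreeing with $e$ on $A\cup\rho(F)A$, and put $\sigma'=g^{-1}\sigma g$. ∎

### Labelled graphs

Let $\Gamma$ be a countable abelian group. A *labelled graph* on a set $Z$ is a family of directed edges, each with a label in $\Gamma$ and a length in $[0,\infty)$. Every edge has a reverse, with the opposite label and the same length. The label and length of a walk are the sums over its edges.

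In all our graphs, any two vertices are joined by walks of every label. Define a pseudometric on $\Gamma\times Z$ by
$$d\big((\gamma,x),(\gamma',y)\big)=\inf\{\text{lengths of walks from $x$ to $y$ with label }\gamma'-\gamma\}.$$
The *space of the graph* is the completion $Y$ of the metric quotient. The group $\Gamma$ acts on it isometrically, by translating the first coordinate.

Suppose that $Z_0\subseteq Z$ is a separable metric space with an isometric action $\rho$ of a subgroup $\Delta\le\Gamma$. Its *standard edges* are the edges $x\to y$ with label $\delta$ and length $d(x,\rho(\delta)y)$, for $x,y\in Z_0$ and $\delta\in\Delta$. By the triangle inequality,

$$\text{a walk of standard edges from $x$ to $y$ with label $\delta$ has length at least }d(x,\rho(\delta)y).\tag{1}$$

If the graph contains the standard edges, then the map $e:Z_0\to Y$, $x\mapsto(0,x)$, is $1$-Lipschitz. It is $\Delta$-equivariant, because the edge $\rho(\delta)x\to x$ with label $\delta$ has length zero. It is an embedding exactly when

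$$\text{for }x,y\in Z_0,\text{ every walk from $x$ to $y$ with label $0$ has length at least }d(x,y).\tag{2}$$

Our vertex sets are unions of one or two such spaces $Z_0$, so $Y$ is separable.

### A criterion for a comeager orbit

The next lemma is due to Rosendal (see [BMT]). We include the proof.

**Lemma 2.2.** *Let a Polish group act continuously and topologically transitively on a Polish space $P$. Suppose that for every open identity neighbourhood $V$, every nonempty open $O\subseteq P$ contains a nonempty open $O'$ such that $VW_1\cap W_2\ne\emptyset$ for all nonempty open $W_1,W_2\subseteq O'$. Then there is a comeager orbit.*

*Proof.* Fix $V$ and such an $O'$. For nonempty open $W\subseteq O'$, the open set $V^{-1}W$ is dense in $O'$. Hence $Vx$ is dense in $O'$ for generic $x\in O'$. The sets $O'$ have dense union, so $Vx$ is somewhere dense for generic $x\in P$. Choose $x$ with this property for all $V$ in a countable neighbourhood base.

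Suppose the orbit of $x$ is covered by closed nowhere dense sets $F_n$. By Baire's theorem, some set $\{g:gx\in F_n\}$ contains a translate $g_0V$. Then $Vx\subseteq g_0^{-1}F_n$, a contradiction. So the orbit is nonmeager. It is analytic and invariant, hence comeager by topological transitivity. ∎

## 3. A comeager orbit for torsion groups

Call $\Lambda=\bigoplus_{i\in\mathbb N}C_i$ *admissible* if the $C_i$ are nontrivial finite cyclic groups and each summand, with finitely many exceptions, is isomorphic to infinitely many others. Every countably infinite bounded abelian group is admissible, with its Prüfer decomposition. So is
$$\Lambda_\infty=\bigoplus_{n\ge2}\ \bigoplus_{\mathbb N}\mathbb Z/n .$$
A *block* of $\Lambda$ is a sum of finitely many of the $C_i$ that includes all the exceptional ones.

The Polish group $\mathrm{Aut}(\Lambda)\times G$ acts continuously on $\mathrm{Hom}(\Lambda,G)$ by
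$$((\alpha,g)\pi)(\lambda)=g\,\pi(\alpha^{-1}\lambda)\,g^{-1}.$$

**Theorem 3.1.** *If $\Lambda$ is admissible, this action has a comeager orbit.*

Let $K$ be a block and write $\Lambda=K\oplus L$, where $L$ is the sum of the remaining summands. Put $\Lambda_K=K\oplus L\oplus L$. Let $\iota_1,\iota_2:\Lambda\to\Lambda_K$ be the two natural inclusions, so that $\iota_1\Lambda\cap\iota_2\Lambda=K$.

A *$K$-amalgam* of $\pi_1,\pi_2\in\mathrm{Hom}(\Lambda,G)$ is an action $\sigma$ of $\Lambda_K$ on a structure $Y$, together with embeddings $e_1,e_2:M\to Y$ such that
$$e_s\pi_s(\lambda)=\sigma(\iota_s\lambda)e_s\qquad(s=1,2,\ \lambda\in\Lambda).$$

**Proposition 3.2 (weak amalgamation).** *Let $O\subseteq\mathrm{Hom}(\Lambda,G)$ be nonempty and open, $K_0$ a block, $A\subseteq M$ finite, and $\varepsilon>0$. There are a block $K\supseteq K_0$, a nonempty open $O'\subseteq O$, and a dense set $D\subseteq O'$ such that any $\pi_1,\pi_2\in D$ have a $K$-amalgam with*
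$$d(e_1a,e_2a)\le\varepsilon\qquad(a\in A).$$

### Proof of Proposition 3.2 in the measure case

For a block $K$, a *$K$-tower* for $\pi$ is a measurable map $f:X\to K$ such that $f(\pi(k)x)=f(x)+k$ almost everywhere, for all $k\in K$. If $K$ acts essentially freely, it has a measurable fundamental domain, so a tower exists.

The actions that are essentially free on $K$ are dense. To see this, apply Lemma 2.1 to the product of a given action with the translation action of $\Lambda$ on its quotient $K$.

*Step 1: choice of $K$ and $O'$.* Shrink $O$ so that membership in it depends only on the restriction to a block $K_1\supseteq K_0$. Choose an action in $O$ that is essentially free on $K_1$. Identify $X$ with $K_1\times[0,1)$ so that $K_1$ translates the first coordinate.

Take a block $K=K_1\oplus J$ and divide $[0,1)$ into $|J|$ equal intervals, indexed by $J$. This identifies $X$ with $K\times[0,1/|J|)$. Let $f:X\to K$ be the projection. If $|J|$ is large enough, then for each $a\in A$ there is $S_a\subseteq K$ with
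$$d(a,f^{-1}S_a)<\varepsilon/4.$$
Let $\pi_0$ be the action in which $\Lambda$ acts through its projection onto $K$, by translating the first coordinate. Its restriction to $K_1$ is the chosen one, so $\pi_0\in O$. Moreover $f$ is a $K$-tower for $\pi_0$.

For any $\pi$, put
$$X_\pi=\{x: f(\pi(k)x)=f(x)+k\ \text{ for all }k\in K\}=\bigcup_{h\in K}\bigcap_{k\in K}\pi(k)^{-1}f^{-1}(h+k).$$
This set is $\pi(K)$-invariant, and its measure depends continuously on $\pi$. Let
$$O'=\{\pi\in O:\mu(X_\pi)>1-\varepsilon/4\},$$
an open neighbourhood of $\pi_0$. Let $D$ consist of the actions in $O'$ that are essentially free on $K$.

Let $\pi_1,\pi_2\in D$. Define a $K$-tower $f_s$ for $\pi_s$ by using $f$ on $X_{\pi_s}$ and an arbitrary tower on the complement. Then
$$d(a,f_s^{-1}S_a)<\varepsilon/2\qquad(a\in A,\ s=1,2).\tag{3}$$

*Step 2: the amalgam.* The group $\Lambda\oplus\Lambda$ acts on $(X\times X,\mu\otimes\mu)$ by $\pi_1\times\pi_2$. Let $N=\{(k,-k):k\in K\}$, and let $Y$ be the measure algebra of $N$-invariant sets. Then $\Lambda_K=(\Lambda\oplus\Lambda)/N$ acts on $Y$. Define $q_1,q_2:X\times X\to X$ by
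$$q_1(x_1,x_2)=\pi_1\big(f_2(x_2)\big)x_1,\qquad q_2(x_1,x_2)=\pi_2\big(f_1(x_1)\big)x_2 .$$

The map $q_1$ preserves measure, because it does so for each fixed $x_2$. It is $N$-invariant, because
$$\pi_1(f_2(x_2)-k)\,\pi_1(k)x_1=q_1(x_1,x_2).$$
Since $\Lambda$ is abelian, we also have $q_1(\pi_1(\lambda)x_1,x_2)=\pi_1(\lambda)q_1(x_1,x_2)$. The symmetric statements hold for $q_2$. So the maps $e_s(a)=q_s^{-1}(a)$ define a $K$-amalgam.

Finally,
$$f_1\big(q_1(x_1,x_2)\big)=f_1(x_1)+f_2(x_2)=f_2\big(q_2(x_1,x_2)\big).$$
Hence $e_1(f_1^{-1}S_a)=e_2(f_2^{-1}S_a)$, and (3) gives $d(e_1a,e_2a)<\varepsilon$. ∎

### Proof of Proposition 3.2 in the metric case

We take $K=K_0$ and $D=O'$. For $a,b\in A$, put
$$r_\pi(a,b)=\inf_{\lambda\in\Lambda}d(a,\pi(\lambda)b).$$
For $k\in K$ and a list $w=((a_1,b_1),\dots,(a_m,b_m))$ of $|w|=m\ge1$ pairs from $A$, put
$$\Phi_\pi(w,k)=\inf\Big\{\sum_{t=1}^m d(a_t,\pi(\lambda_t)b_t):\ \lambda_t\in\Lambda,\ \lambda_1+\dots+\lambda_m=k\Big\}.$$

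*Step 1: there is a nonempty open $O'\subseteq O$ such that*
$$|\Phi_{\pi_1}(w,k)-\Phi_{\pi_2}(w,k)|\le2\varepsilon|w|\qquad\text{for all }\pi_1,\pi_2\in O'\text{ and all }w,k.\tag{4}$$

The countably many functions $\pi\mapsto r_\pi(a,b)$ and $\pi\mapsto\Phi_\pi(w,k)$ are real-valued and upper semicontinuous. Each therefore has a comeager set of continuity points. Choose a common continuity point $\pi_0\in O$, and write $r=r_{\pi_0}$.

Choose elements $\lambda_{ab}\in\Lambda$, then a finite subgroup $K'$ containing them and $K$, and then a constant $c$, such that for $\pi=\pi_0$,
$$d(a,\pi(\lambda_{ab})b)<r(a,b)+\varepsilon/2,\qquad d(a,\pi(\lambda)b)<c\qquad(a,b\in A,\ \lambda\in K').$$
Let $O'\subseteq O$ be an open neighbourhood of $\pi_0$ on which these inequalities persist and on which, in addition,

- $r_\pi(a,b)>r(a,b)-\varepsilon/2$ for all $a,b\in A$;
- $|\Phi_\pi(w,k)-\Phi_{\pi_0}(w,k)|<\varepsilon$ for the finitely many $(w,k)$ with $|w|\le c/\varepsilon$.

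The last condition gives (4) when $|w|\le c/\varepsilon$. For $\pi\in O'$ and any $w$ of length $m$,
$$\sum_t r(a_t,b_t)-\frac{m\varepsilon}2\ \le\ \Phi_\pi(w,k)\ \le\ \sum_t r(a_t,b_t)+\frac{m\varepsilon}2+c.$$
For the upper bound, take $\lambda_t=\lambda_{a_tb_t}$ for $t<m$; the remaining element $\lambda_m$ then lies in $K'$. So the left side of (4) is at most $m\varepsilon+c$. This is at most $2m\varepsilon$ when $m>c/\varepsilon$, which proves (4).

*Step 2: the amalgam.* Let $\pi_1,\pi_2\in O'$. Take two disjoint copies $M_1,M_2$ of $M$, with $\iota_s\Lambda$ acting on $M_s$ through $\pi_s$. Consider the $\Lambda_K$-labelled graph on $M_1\sqcup M_2$ with the following edges:

- the standard edges of $M_1$ and of $M_2$;
- for each $a\in A$, a *bridge* in each direction between the two copies of $a$, with label $0$ and length $\varepsilon$.

Let $Y$ be its space and $e_s:M_s\to Y$ the natural maps. The bridges give $d(e_1a,e_2a)\le\varepsilon$. By symmetry, it remains to verify (2) for $M_1$.

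Consider a walk with label $0$ between points $x,y\in M_1$. If it stays in $M_1$, apply (1). Otherwise it makes $m\ge1$ excursions into $M_2$. Say that the $t$-th excursion enters at $a_t$, leaves at $b_t$, and has label $\iota_2\lambda_t$. By (1), its length, including its two bridges, is at least $2\varepsilon+d(a_t,\pi_2(\lambda_t)b_t)$.

All labels outside the excursions lie in $\iota_1\Lambda$, and the total label is $0$. Hence $k=\sum_t\lambda_t$ belongs to $K$. Put $w=((a_t,b_t))_{t\le m}$. By (4), the excursions have total length at least
$$2m\varepsilon+\Phi_{\pi_2}(w,k)\ge\Phi_{\pi_1}(w,k).$$

Let $\ell$ be the length of the rest of the walk. Given any $\lambda_1',\dots,\lambda_m'\in\Lambda$ with sum $k$, replace the $t$-th excursion by the standard edge $a_t\to b_t$ of $M_1$ with label $\iota_1\lambda'_t$. The new walk stays in $M_1$ and has label $0$. So (1) gives
$$\ell+\sum_t d(a_t,\pi_1(\lambda_t')b_t)\ge d(x,y).$$
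Taking the infimum, $\ell+\Phi_{\pi_1}(w,k)\ge d(x,y)$. Thus the original walk has length at least $d(x,y)$. ∎

### Proof of Theorem 3.1

We check the hypotheses of Lemma 2.2.

*Topological transitivity.* Let $\pi_1,\pi_2$ be actions and $K$ a block. Their restrictions to $K$ embed in a common $K$-action. In the measure case, use the product. In the metric case, choose a $\pi_s(K)$-orbit $B_s$ in a copy $M_s$ of $M$, and a constant $c$ larger than both diameters. Extend the two metrics to $M_1\sqcup M_2$ by
$$d(x,y)=d(x,B_1)+c+d(y,B_2)\qquad(x\in M_1,\ y\in M_2).$$

Embed the common action in an action on $M$, and let $\Lambda$ act through its projection onto $K$. By Lemma 2.1, for $s=1,2$ and any finite $A$, this action has a conjugate agreeing with $\pi_s$ on $K\times A$. As $K$ and $A$ are arbitrary, this proves topological transitivity.

*The local condition.* Let $V$ and $O$ be given. For some $K_0,A,\varepsilon$, the set $V$ contains all $(\alpha,g)$ with $\alpha|_{K_0}=\mathrm{id}$ and $d_A(g,1)\le\varepsilon$. Take $K,O',D$ from Proposition 3.2.

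Let $W_1,W_2\subseteq O'$ be nonempty and open, and choose $\pi_s\in W_s\cap D$. Let $(\sigma,e_1,e_2)$ be the amalgam given by the proposition. By universality, assume that it acts on $M$. Choose a block $K'\supseteq K$ and a finite set $A'\supseteq A$ such that $W_s$ contains every action agreeing with $\pi_s$ on $K'\times A'$.

Every summand of $\Lambda$ outside $K$ is repeated infinitely often. So there are isomorphisms $\beta_s:\Lambda\to\Lambda_K$ that agree with $\iota_s$ on $K'$. Choose $g_s\in G$ agreeing with $e_s$ on $\pi_s(K')A'$. Then
$$\pi_s'=g_s^{-1}(\sigma\circ\beta_s)g_s\in W_s.$$
The pair $(\alpha,g)=(\beta_2^{-1}\beta_1,\ g_2^{-1}g_1)$ sends $\pi_1'$ to $\pi_2'$. It lies in $V$, since $\alpha|_K=\mathrm{id}$ and $d(ga,a)=d(e_1a,e_2a)\le\varepsilon$ for $a\in A$. ∎

The conjugacy class of $\overline{\pi(\Lambda)}$ is constant on each orbit of $\mathrm{Aut}(\Lambda)\times G$. For admissible $\Lambda$, define $H_G(\Lambda)=\overline{\pi(\Lambda)}$ for some $\pi$ in the comeager orbit. **This proves Theorem A for bounded groups.** Put $H_G=H_G(\Lambda_\infty)$.

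## 4. Changing the acting group

In this section $\Delta\le\Gamma$ are countable abelian groups, and
$$\mathrm{Res}:\mathrm{Hom}(\Gamma,G)\to\mathrm{Hom}(\Delta,G)$$
is the restriction map. We show that it is category-preserving when $\Delta$ is unbounded.

For $\mathrm{Aut}(\mu)$, results of this kind are due to King [K], Ageev [A] and Melleray [M1], and I claim no novelty in that case. The proof below also covers $\mathrm{Iso}(\mathbb U)$. The use of such maps to compare generic closures follows [MT, Section 8].

**Lemma 4.1 (small roots).** *Suppose that $\Gamma=\Delta+\mathbb Zs$ and $[\Gamma:\Delta]=n<\infty$. Let $\rho\in\mathrm{Hom}(\Delta,G)$ satisfy $d_A(\rho(ns),1)\le\varepsilon$. Then there are an action $\sigma$ of $\Gamma$ on a structure $Y$ and a $\Delta$-equivariant embedding $e:M\to Y$ such that $d(\sigma(s)ea,ea)\le\varepsilon$ for all $a\in A$.*

*Proof.* Put $\delta=ns\in\Delta$.

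In the measure case, use $X\times\{0,\dots,n-1\}$, with the uniform measure on the second factor. Let $\Delta$ act on the first coordinate, and put
$$\sigma(s)(x,j)=(x,j+1)\quad(j<n-1),\qquad \sigma(s)(x,n-1)=(\rho(\delta)x,0).$$
This map commutes with $\Delta$ and its $n$-th power is $\sigma(\delta)$, so we obtain an action of $\Gamma$. For $e(a)=a\times\{0,\dots,n-1\}$ we have $d(\sigma(s)ea,ea)=d(\rho(\delta)a,a)/n\le\varepsilon$.

In the metric case, take the standard edges of $\rho$ on $M$. At each $a\in A$, add a positive loop with label $s$ and a negative loop with label $-s$, both of length $\varepsilon$. We must check (2).

In a walk with label $0$, the signed number of added loops is a multiple $qn$ of $n$, and their total label is $q\delta$. If $q=0$, delete these loops. Otherwise, delete all but one of them, say at $a$, and replace that one by the standard edge $a\to a$ with label $q\delta$. This edge has length at most $|q|\varepsilon$, while at least $|q|$ loops were removed. In both cases we obtain a walk of standard edges with label $0$ and no greater length. Apply (1). ∎

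**Lemma 4.2.** *The map $\mathrm{Res}$ has dense image.*

*Proof.* Write $\Gamma$ as the union of a chain $\Delta=\Delta_0\le\Delta_1\le\cdots$, adding one generator at each step. Every action of $\Delta_j$ on $M$ embeds $\Delta_j$-equivariantly in an action of $\Delta_{j+1}$ on $M$. For finite index, this follows from Lemma 4.1 and universality. For infinite index, $\Delta_{j+1}\cong\Delta_j\oplus\mathbb Z$, and the new generator may act trivially.

Start with any action of $\Delta$ and iterate. Then $\Gamma$ acts on the completion of the direct limit. Apply Lemma 2.1. ∎

**Lemma 4.3.** *If $\Delta$ is unbounded, then $\overline{\pi(\Delta)}=\overline{\pi(\Gamma)}$ for generic $\pi\in\mathrm{Hom}(\Gamma,G)$.*

*Proof.* The condition says that each $\pi(\gamma)$ is arbitrarily close to elements of $\pi(\Delta)$, so it is $G_\delta$. Let $O$ be nonempty and open. By (MT1), $O$ contains a homomorphism that factors through a copy of $L^0(\mathbb T)$ in $G$.

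A homomorphism $\Gamma\to L^0(\mathbb T)$ is given by a measurable map $[0,1]\to\widehat\Gamma$. Approximate this map by one with finitely many values. We find in $O$ a homomorphism $\theta\circ\chi$, where $\chi\in\mathrm{Hom}(\Gamma,\mathbb T^m)$ and $\theta:\mathbb T^m\to G$ is a continuous homomorphism.

The restriction $\widehat\Gamma^m\to\widehat\Delta^m$ is a continuous surjective homomorphism of compact groups, hence is open. By (MT2), we can perturb $\chi$ so that $\chi(\Delta)$ is dense in $\mathbb T^m$, while keeping $\theta\circ\chi\in O$. Both closures then equal $\theta(\mathbb T^m)$. ∎

**Proposition 4.4.** *If $\Delta$ is unbounded, then $\mathrm{Res}$ is category-preserving.*

*Proof.* Let $O\subseteq\mathrm{Hom}(\Gamma,G)$ be nonempty and open. By (MT4), we must show that $\mathrm{Res}(O)$ is somewhere dense.

First suppose that $\Gamma=\Delta+\mathbb Zt$. By Lemma 4.3, choose $\pi\in O$ with $\pi(t)\in\overline{\pi(\Delta)}$. There are an open neighbourhood $O_0$ of $\pi|_\Delta$, a finite set $A$, and $\varepsilon>0$ such that
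$$O\supseteq\{\sigma:\ \sigma|_\Delta\in O_0,\ d_A(\sigma(t),\pi(t))<2\varepsilon\}.$$

Suppose the index is infinite, so that $\Gamma=\Delta\oplus\mathbb Zt$. Choose $\gamma\in\Delta$ with $d_A(\pi(\gamma),\pi(t))<\varepsilon$. Every $\rho$ sufficiently close to $\pi|_\Delta$ extends to an element of $O$ by $t\mapsto\rho(\gamma)$. This is the argument of [MT, Lemma 8.7].

Suppose the index is $n<\infty$. Choose $\gamma\in\Delta$ with $d_A(\pi(\gamma),\pi(t))<\varepsilon/n$, and put $s=t-\gamma$. By left invariance, $d_A(\pi(ns),1)<\varepsilon$. So the open set
$$O_1=\{\rho\in O_0:\ d_A(\rho(\gamma),\pi(t))<\varepsilon,\ \ d_A(\rho(ns),1)<\varepsilon\}$$
contains $\pi|_\Delta$. Let $W\subseteq O_1$ be nonempty and open. Lemmas 4.1 and 2.1 give $\sigma\in\mathrm{Hom}(\Gamma,G)$ with $\sigma|_\Delta\in W$ and $d_A(\sigma(s),1)\le\varepsilon$. Then
$$d_A(\sigma(t),\pi(t))\le d_A(\sigma(\gamma)\sigma(s),\sigma(\gamma))+d_A(\sigma(\gamma),\pi(t))<2\varepsilon,$$
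so $\sigma\in O$. Thus $\mathrm{Res}(O)$ is dense in $O_1$.

By composition, the proposition holds whenever $\Gamma/\Delta$ is finitely generated.

In general, we may assume that $O$ is the preimage of a nonempty open set $O_2\subseteq\mathrm{Hom}(\Gamma_0,G)$, where $\Delta\le\Gamma_0\le\Gamma$ and $\Gamma_0/\Delta$ is finitely generated. By Lemma 4.2, the image of $O$ is dense in $O_2$. Hence $\mathrm{Res}(O)$ is dense in the image of $O_2$ in $\mathrm{Hom}(\Delta,G)$, and that image is somewhere dense. ∎

### Proof of Theorem A for unbounded groups

Let $\Gamma$ be unbounded. Apply Lemma 4.3 to both summands of $\Gamma\oplus\Lambda_\infty$. For generic $\pi\in\mathrm{Hom}(\Gamma\oplus\Lambda_\infty,G)$, we get
$$\overline{\pi(\Gamma)}=\overline{\pi(\Gamma\oplus\Lambda_\infty)}=\overline{\pi(\Lambda_\infty)}.$$
By Theorem 3.1 and Proposition 4.4, the last group is generically conjugate to $H_G$.

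Let $\mathcal S$ be the set of $\rho\in\mathrm{Hom}(\Gamma,G)$ such that $g\rho(\Gamma)g^{-1}$ is a dense subgroup of $H_G$ for some $g\in G$. This set is analytic, so it has the Baire property. We have shown that its preimage under the surjection
$$\mathrm{Res}:\mathrm{Hom}(\Gamma\oplus\Lambda_\infty,G)\to\mathrm{Hom}(\Gamma,G)$$
is comeager.

Suppose that $\mathcal S$ is meager in a nonempty open set $O$. By Proposition 4.4, $\mathrm{Res}^{-1}(\mathcal S)$ is then meager in the nonempty open set $\mathrm{Res}^{-1}(O)$, a contradiction. So $\mathcal S$ is comeager. ∎

### Proof of Corollary D

By Theorem A and (MT3), the set $\Omega$ of those $T$ for which $C(T)=\overline{\langle T\rangle}$ and this group is conjugate to $H_G$ is comeager. Such a group is maximal abelian, which proves (1). For $S,T\in\Omega$, the group $\overline{\langle S\rangle}$ is conjugate to $\overline{\langle T\rangle}$, which proves (2).

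For (3), view $\mathrm{Hom}(\mathbb Z^2,G)$ as the space of commuting pairs $(T,S)$. Both coordinate projections are category-preserving. If $B$ is comeager, then $S\in B$ for generic $(T,S)$. By (MT4), $B\cap C(T)$ is comeager in $C(T)$ for generic $T$. (For $\mathrm{Aut}(\mu)$ this step is [S1, Lemma 3].) Take such a $T$ in $\Omega$ and conjugate $C(T)$ to $H_G$. This shows that $B\cap H_G$ is comeager in $H_G$.

If $B$ is not comeager, then its complement is, because $G$ has a dense conjugacy class (Rokhlin for $\mathrm{Aut}(\mu)$, and [KR] for $\mathrm{Iso}(\mathbb U)$). Apply the same argument to the complement. ∎

## 5. The Lévy property

By Theorem A, it suffices to prove Theorems B and C for a group $\Lambda$ that is either $\Lambda_\infty$ or an infinite bounded group with $(*)$. Fix such a $\Lambda$ for the rest of the paper. It has the following property.

> **(†)** For every block $K$ and every $m\ge1$, every homomorphism $K\to K^m$ extends to a homomorphism $\psi:\Lambda\to K^m$ that maps some block $K'\supseteq K$ onto $K^m$.

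Indeed, each cyclic summand of $K$ is a quotient of infinitely many summands of $\Lambda$ outside $K$.

Also fix increasing finite sets $A_n\subseteq M$ with dense union. The sets $\{g:d_{A_n}(g,1)<1/n\}$ form a neighbourhood base at the identity of $G$.

The use of Hamming powers below follows Glasner's treatment of $L^0(\mathbb T)$ and Pestov's proof that $\mathrm{Iso}(\mathbb U)$ is Lévy; see [P1, P2] and also [CL].

Call a block $K'$ *$(A,\varepsilon)$-concentrated for $\pi$* if any two sets $B,B'\subseteq K'$ of size at least $\varepsilon|K'|$ contain elements $b\in B$ and $b'\in B'$ with $d_A(\pi(b),\pi(b'))<\varepsilon$.

**Lemma 5.1.** *For every block $K_0$, finite $A$ and $\varepsilon>0$, the set of $\pi$ having an $(A,\varepsilon)$-concentrated block $K'\supseteq K_0$ is open and dense.*

*Proof.* Openness is clear. Fix $\pi$ and a neighbourhood $O$ of it. Enlarge $A$ and choose a block $K\supseteq K_0$ so that $O$ contains every action agreeing with $\pi$ on $K\times A$. Choose $c>\max_{k\in K}d_A(\pi(k),1)$ and an integer $m>c^2/\varepsilon^4$.

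Let $Y=M^m$, with the metric $\frac1m\sum_i d(x_i,y_i)$. In the measure case this is the measure algebra of $X\times\{1,\dots,m\}$. The group $K^m$ acts on $Y$ coordinatewise, through $\pi$.

By (†), extend the diagonal map $K\to K^m$ to $\psi:\Lambda\to K^m$, with $\psi(K')=K^m$ for a block $K'\supseteq K$. Then $\Lambda$ acts on $Y$ through $\psi$, and the diagonal embedding $M\to Y$ is $K$-equivariant. Lemma 2.1 gives $\pi'\in O$ with
$$d_A(\pi'(\lambda),\pi'(\lambda'))\le c\,h(\psi\lambda,\psi\lambda'),$$
where $h$ is the normalized Hamming metric on $K^m$.

Let $B,B'\subseteq K'$ have size at least $\varepsilon|K'|$. Then $\psi B$ and $\psi B'$ have uniform measure at least $\varepsilon$ in $K^m$. Let $\tau$ be the Hamming distance between these two sets.

The function $F=h(\cdot,\psi B)$ changes by at most $1/m$ when one coordinate changes. So $\mathrm{Var}\,F\le1/m$, by the Efron–Stein inequality. On the other hand, for independent uniform $x,y\in K^m$,
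$$\mathrm{Var}\,F=\tfrac12\,\mathbb E\big(F(x)-F(y)\big)^2\ge\varepsilon^2\tau^2.$$
Thus $c\tau\le c/(\varepsilon\sqrt m)<\varepsilon$, and $K'$ is $(A,\varepsilon)$-concentrated for $\pi'$. ∎

*Proof of Theorem B.* By Lemma 5.1 and Baire's theorem, there are $\pi$ in the comeager orbit and increasing blocks $K_n$ exhausting $\Lambda$ such that $K_n$ is $(A_n,1/n)$-concentrated for $\pi$. The finite groups $\pi(K_n)$ increase, and their union is dense in $\overline{\pi(\Lambda)}$.

Let $V$ be an identity neighbourhood, and let the sets $B_n\subseteq\pi(K_n)$ have measures with positive lower limit. For large $n$, the measure of $B_n$ is at least $1/n$, and $V$ contains every element of $\overline{\pi(\Lambda)}$ with $d_{A_n}(g,1)<1/n$. Then $\pi(K_n)\setminus B_nV$ has measure less than $1/n$. Otherwise the preimages in $K_n$ of this set and of $B_n$ would contradict concentration. So $\overline{\pi(\Lambda)}$ is Lévy. ∎

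## 6. Unitary representations in the metric case

Now let $G=\mathrm{Iso}(\mathbb U)$. The next lemma is Shamir's secret-sharing construction [Sh], in the cyclotomic form of Desmedt and Frankel [DF]. The averaging argument at the end is in the spirit of Herer and Christensen [HC].

**Lemma 6.1.** *Let $K$ be a finite abelian group and $R\ge1$. There are a group $Q\supseteq K$, isomorphic to a finite power of $K$, and subgroups $P_1,\dots,P_{2R}\le Q$ such that:*

1. *any $R+1$ of the $P_i$ generate $Q$;*
2. *the sum of any $R$ of the $P_i$ meets $K$ only in $0$.*

*Proof.* Choose a prime $q>2R$ not dividing $|K|$, and a primitive $q$-th root of unity $\zeta$. Put $E=K\otimes\mathbb Z[\zeta]\cong K^{q-1}$. Since $\prod_{j=1}^{q-1}(1-\zeta^j)=q$, the elements $\zeta^i-\zeta^j$ with $i\not\equiv j\pmod q$ are invertible in $\mathbb Z[\zeta]$ modulo $|K|$.

Let $Q=E^{R+1}$, embed $K$ by $k\mapsto(k\otimes1,0,\dots,0)$, and put
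$$P_i=\{(v,\zeta^iv,\zeta^{2i}v,\dots,\zeta^{Ri}v):v\in E\}.$$
For $|I|=R+1$, the Vandermonde matrix $(\zeta^{ij})_{i\in I,\,0\le j\le R}$ is invertible modulo $|K|$. This gives the first assertion. For $|I|=R$, the matrix $(\zeta^{ij})_{i\in I,\,1\le j\le R}$ is also invertible modulo $|K|$. So an element of $\sum_{i\in I}P_i$ whose last $R$ coordinates vanish is zero. This gives the second. ∎

**Lemma 6.2.** *Fix $\lambda\in\Lambda$, a finite set $A\subseteq\mathbb U$ and $\varepsilon>0$. For an open dense set of $\pi\in\mathrm{Hom}(\Lambda,G)$, there are $R\ge1$ and finite subgroups $P_1',\dots,P_{2R}'\le\Lambda$ such that:*

1. *$d_A(\pi(p),1)<\varepsilon$ for all $p\in\bigcup_iP_i'$;*
2. *the sum of any $R+1$ of the $P_i'$ contains $\lambda$.*

*Proof.* Openness is clear. Fix $\pi$ and a neighbourhood $O$ of it. Choose a block $K\ni\lambda$ and enlarge $A$ to a finite $\pi(K)$-invariant set, so that $O$ contains every action agreeing with $\pi$ on $K\times A$. Choose $R\ge1$ with $R\varepsilon/2\ge\mathrm{diam}\,A$, and take $Q$ and the $P_i$ from Lemma 6.1.

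Form a $Q$-labelled graph on $A$. It has the standard edges of the $K$-action. It also has, at each point and for each $p\in\bigcup_iP_i$, an added loop with label $p$ and length $\varepsilon/2$.

Consider a walk with label $0$. If it uses more than $R$ added loops, its length exceeds $\mathrm{diam}\,A$. Otherwise, the total label of its added loops lies both in $K$ and in a sum of $R$ of the $P_i$, so it is $0$. Deleting these loops leaves a walk of standard edges with label $0$. In both cases the inequality in (2) holds. Hence $A$ embeds $K$-equivariantly in the space $Y$ of the graph.

By (†), extend the inclusion $K\to Q$ to $\psi:\Lambda\to Q$, with $\psi(K')=Q$ for a block $K'\supseteq K$. Let $\Lambda$ act on $Y$ through $\psi$, and put $P_i'=K'\cap\psi^{-1}(P_i)$. Lemma 2.1 gives $\pi'\in O$ with $d_A(\pi'(p),1)\le\varepsilon/2$ for all $p\in\bigcup_iP'_i$.

The sum of any $R+1$ of the $P_i'$ contains $K'\cap\ker\psi$ and maps onto $Q$. It therefore equals $K'$, which contains $\lambda$. ∎

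*Proof of Theorem C.* Choose $\pi$ in the comeager orbit that satisfies the conclusion of Lemma 6.2 for all $\lambda\in\Lambda$ and all pairs $(A,\varepsilon)=(A_n,1/n)$. Let $u$ be a strongly continuous unitary representation of $H=\overline{\pi(\Lambda)}$, and let $\xi$ be a unit vector. By Bochner's theorem, there is a probability measure $\nu$ on $\widehat\Lambda$ such that
$$\langle u(\pi(\lambda))\xi,\xi\rangle=\int\chi(\lambda)\,d\nu(\chi)\qquad(\lambda\in\Lambda).$$

Fix $\lambda\in\Lambda$ and $\eta>0$. Choose $n$ so that $\mathrm{Re}\langle u(g)\xi,\xi\rangle\ge1-\eta$ whenever $g\in H$ and $d_{A_n}(g,1)<1/n$. Take the corresponding subgroups $P_1',\dots,P'_{2R}$. Averaging over $P_i'$ gives
$$\nu\{\chi:\chi|_{P_i'}=1\}=\frac1{|P_i'|}\sum_{p\in P_i'}\langle u(\pi(p))\xi,\xi\rangle\ge1-\eta.$$

A character with $\chi(\lambda)\ne1$ is trivial on at most $R$ of the $2R$ subgroups. Therefore
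$$R\cdot\nu\{\chi:\chi(\lambda)\ne1\}\le\sum_{i=1}^{2R}\nu\{\chi:\chi|_{P_i'}\ne1\}\le2R\eta.$$
Since $\eta$ is arbitrary, $\chi(\lambda)=1$ for $\nu$-almost every $\chi$, and so $u(\pi(\lambda))\xi=\xi$. As $\lambda$ and $\xi$ are arbitrary and $\pi(\Lambda)$ is dense in $H$, the representation $u$ is trivial.

Finally, $L^0(\mathbb T)$ and $H_{\mathrm{Aut}(\mu)}$ are nontrivial groups with faithful continuous unitary representations, namely the multiplication representation and the Koopman representation. So neither is isomorphic to $H_{\mathrm{Iso}(\mathbb U)}$. ∎
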